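# The hyperbolic plane embeds smoothly and isometrically in $\mathbb R^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a $C^\infty$ isometric embedding of the complete hyperbolic plane into an arbitrarily small ball of $\mathbb R^4$. By Hilbert's theorem the dimension is optimal. It follows that $\mathbb H^n$ has a smooth isometric embedding in $\mathbb R^{4n-4}$, and a proper one in $\mathbb R^{4n-3}$.

## 1. Introduction

Let $\mathbb H^n$ be the complete simply connected $n$-manifold of curvature $-1$. Hilbert [Hi] proved in 1901 that $\mathbb H^2$ has no smooth isometric immersion in $\mathbb R^3$. This raised the problem of finding the smallest Euclidean space that contains a smooth copy of $\mathbb H^2$; see the survey [Bo]. The best previous results known to me are these.

* Blanuša [Bl] embedded $\mathbb H^2$ smoothly and isometrically in $\mathbb R^6$.
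* Rozendorn [Ro] gave a smooth isometric immersion in $\mathbb R^5$.
* In $\mathbb R^4$, Poznyak [Po] immersed every compact disc, and Sabitov [Sa] obtained a piecewise analytic but non-smooth immersion of the whole plane. Lumiste [Lu] excluded the whole plane from two special classes of surfaces in $\mathbb R^4$.
* Henke [He] immersed $\mathbb H^n$ in $\mathbb R^{4n-3}$. Henke and Nettekoven [HN] embedded it properly in $\mathbb R^{6n-6}$.
* In the other direction, a recent preprint of Moore [M2] excludes isometric immersions $\mathbb H^n\to\mathbb R^{2n-1}$.

To my knowledge, the embedding problem for $\mathbb H^2$ was open in both $\mathbb R^4$ and $\mathbb R^5$. We settle it. An *embedding* means an immersion that is a homeomorphism onto its image.

**Theorem 1.** *For every $\varepsilon>0$ there is a $C^\infty$ isometric embedding of $\mathbb H^2$ into a ball of radius $\varepsilon$ in $\mathbb R^4$.*

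Thus the least dimension is exactly four, both for smooth isometric embeddings and for smooth isometric immersions. The bounds of [He] and [HN] also improve in every dimension.

**Theorem 2.** *For every $n\ge2$, the space $\mathbb H^n$ has a $C^\infty$ isometric embedding in $\mathbb R^{4n-4}$ and a proper $C^\infty$ isometric embedding in $\mathbb R^{4n-3}$.*

We do not decide whether an embedding of $\mathbb H^2$ in $\mathbb R^4$ can be proper or real analytic.

### The idea

Our construction is related to the device that underlies the local theory of Ivey and Landsberg [IL, §§1–2], which goes back to Cartan and to Berger, Bryant and Griffiths. One adjoins a positive quadratic form to the second fundamental form, so that the Gauss equation becomes that of a flat submanifold. In the critical codimension the enlarged form is then diagonal in a *principal frame*, just as for a product of circles. For hyperbolic space this frame integrates to coordinates in which
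$$g=\sum_j \frac{dx_j^2}{1+|b_j|^2},$$
where the $b_j$ are the principal normals [M1, DOV]. So an immersion of this type produces an orthogonal net with bounded coefficients.

Here the net comes before the immersion. We first show that $\mathbb H^2$ has a global orthogonal net
$$g=r_1^2\,d\phi_1^2+r_2^2\,d\phi_2^2$$
whose coefficients $r_j$ are uniformly small in $C^{2,\alpha}$. We then wind the two coordinates around two circles. The map $(r_1e^{i\phi_1},r_2e^{i\phi_2})$ induces the metric $g+dr_1^2+dr_2^2$, which is nearly hyperbolic. Multiplying both radii by $e^u$ and solving one elliptic equation for $u$ makes the curvature exactly $-1$. This gives an immersion. To make it injective, we arrange that the two ends of each coordinate wind around different centres.

Rapidly winding circles are classical in this subject [Bl, Ro, Po]. So is correcting an oscillating torus by an implicit function argument; compare [Gr, §3.2.4]. The main new ingredient is the net of Section 3, which makes the errors uniformly small on the entire plane. The proofs below use only standard differential geometry and elliptic theory.

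## 2. Notation

Let $H=\{y_0^2-y_1^2-y_2^2=1,\ y_0>0\}$ be the hyperboloid model, with metric $g$. Norms, inner products, $\nabla$ and $\Delta=\operatorname{tr}\nabla^2$ on $H$ refer to $g$. The indices $j,l$ take the values $1,2$.

Define global coordinates $(X_1,X_2):H\to\mathbb R^2$ by $\sinh X_j=y_j$. They are the signed distances to two perpendicular geodesics. We have $|dy_j|^2=1+y_j^2$, $\langle dy_1,dy_2\rangle=y_1y_2$ and $\nabla^2y_j=y_jg$. Hence
$$|dX_j|=1,\qquad \langle dX_1,dX_2\rangle=\tanh X_1\tanh X_2,\qquad \nabla^2X_j=\tanh X_j\,(g-dX_j^2).\tag{1}$$
In particular, $\nabla^kX_j$ is bounded for each $k\ge1$, and $\Delta X_j=\tanh X_j$. Let $\sigma_j$ be the isometry that changes the sign of $X_j$ and preserves the other coordinate. A function is *symmetric* if it is invariant under $\sigma_1$ and $\sigma_2$.

Fix $\alpha=1/10$. We use the uniform norms
$$\|w\|_0=\sup_H|w|,\qquad \|w\|_{k,\alpha}=\sup_{p\in H}\|w\circ\exp_p\|_{C^{k,\alpha}(B_1)},$$
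and write $C^{k,\alpha}$ for the corresponding Banach spaces. The usual product inequality on the Euclidean unit ball gives
$$\|ww'\|_{2,\alpha}\le C\big(\|w\|_0\|w'\|_{2,\alpha}+\|w\|_{2,\alpha}\|w'\|_0\big).\tag{2}$$
For $0<\delta<1$, interpolation between $C^2$ and $C^3$ gives
$$|\nabla^kw|\le A\delta^{-k}\ \ (0\le k\le3)\quad\Longrightarrow\quad\|w\|_{2,\alpha}\le CA\delta^{-2-\alpha}.\tag{3}$$

The construction depends on one sufficiently small parameter $\delta>0$. The constants $c,C,C_k$, and those implicit in $O(\cdot)$, do not depend on $\delta$.

## 3. An orthogonal net

The functions $X_1,X_2$ have bounded derivatives, but their gradients are not orthogonal. We make them orthogonal while changing each $X_j$ only on a compact part of each strip $\{|X_j|\le a\}$.

**Lemma 3.** *For small $\delta$ there is a diffeomorphism $(x_1,x_2):H\to\mathbb R^2$ such that*
$$g=v_1^2\,dx_1^2+v_2^2\,dx_2^2,\qquad v_j=1/|dx_j|,$$
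*with the following properties.*

*(a) The reflection $\sigma_j$ changes the sign of $x_j$ and preserves the other coordinate.*

*(b) We have $|x_j|\ge|X_j|$. For every $a>0$, we have $x_j=X_j$ and $v_j=1$ on $\{|X_j|\le a\}$ outside a compact set.*

*(c) On $\{|X_j|<5\delta\}$, for every $k\ge0$,*
$$|\nabla^k(x_j-X_j)|\le C_k\delta^{3-k},\qquad |\nabla^k(v_j-1)|\le C_k\delta^{2-k}.$$

*Proof.* Fix a smooth even function $h\ge0$ that vanishes on $[-1,1]$, is nondecreasing on $[0,\infty)$, and satisfies
$$h(r)=r\big(1+\tfrac12\sin\log r\big)\qquad(r\ge2).$$
This is possible because the displayed expression is positive and increasing. As $r\to\infty$,
$$h(r)\to\infty,\qquad \limsup\,(h(r)-r)=+\infty,\qquad\liminf\,(h(r)-r)=-\infty.\tag{4}$$

Fix a smooth $\chi_0:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,5]$ and to $1$ on $[6,\infty)$. Put
$$\chi=\chi_0\Big(\frac{|X_1|-h(X_2)}{\delta}\Big).$$
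This function is symmetric, and it is smooth because it vanishes near $X_1=0$. It equals $0$ on $U_1$ and $1$ on $U_2$, where
$$U_1=\{|X_1|<h(X_2)+5\delta\},\qquad U_2=\{|X_1|>h(X_2)+6\delta\}.$$

Define $\omega$ by $\tanh\omega=\tanh X_1\tanh X_2$, and set
$$a_1=\tanh(\chi\omega),\qquad a_2=\tanh((1-\chi)\omega),$$
$$\theta_1=dX_1-a_1\,dX_2,\qquad\theta_2=dX_2-a_2\,dX_1.$$
These forms vanish nowhere. By (1) and the addition formula for $\tanh$,
$$\langle\theta_1,\theta_2\rangle=(1+a_1a_2)\tanh\omega-a_1-a_2=0.$$

*The leaves.* Let $\{j,l\}=\{1,2\}$. The leaves of $\ker\theta_j$ are the solutions of
$$\frac{dX_j}{dX_l}=a_j(X_1,X_2).\tag{5}$$
The function $a_j$ is odd in each variable and satisfies $|a_j|<1$ and $X_1X_2a_j\ge0$. So every solution is defined for all $X_l\in\mathbb R$ and is even in $X_l$. Along a solution, $|X_j|$ is nondecreasing in $|X_l|$, and
$$|X_j|\le A+|X_l|,\tag{6}$$
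where $A$ is the value of $|X_j|$ at $X_l=0$.

We claim that each leaf of $\ker\theta_j$ meets $U_j$ at a point with $X_l>0$.

For $j=1$, use (4) to choose $r>0$ with $h(r)>A+r$. By (6), the point of the leaf with $X_2=r$ lies in $U_1$.

For $j=2$, choose $r>A$ with $h(r)<r-A-6\delta$. At the point of the leaf with $X_1=r-A$ we have $|X_2|\le r$. Hence $h(X_2)+6\delta<X_1$, and this point lies in $U_2$. The claim is proved.

Starting at any point of $U_j$ with $X_l\ge0$, the ray on which $X_j$ is constant and $X_l$ increases stays in $U_j$. This ray solves (5), because $a_j=0$ on $U_j$. Thus $X_j$ is eventually constant along every leaf.

*The coordinates.* Define $x_j(p)$ to be this eventual value on the leaf through $p$. Since $U_j$ is open, $x_j$ is locally the value of the solution of (5) at one fixed large $X_l$. So $x_j$ is smooth and $\partial x_j/\partial X_j>0$. Being constant on leaves, it satisfies $dx_j=(\partial x_j/\partial X_j)\,\theta_j$. Thus $dx_1$ and $dx_2$ are nonzero and orthogonal.

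The properties of the leaves give (a), the inequality $|x_j|\ge|X_j|$, and the identity $x_j=X_j$ on $U_j$. In particular $(x_1,x_2)$ is a proper local diffeomorphism to $\mathbb R^2$. It is therefore a covering map, hence a diffeomorphism.

The set $\{|X_1|\le a\}\setminus U_1$ is compact because $h(r)\to\infty$. The set $\{|X_2|\le a\}\setminus U_2$ is compact because $|X_1|\le h(a)+6\delta$ on it. This proves (b).

*Proof of (c).* For $j=1$, the whole strip lies in $U_1$. For $j=2$, the part of the strip with $|X_1|>6\delta$ lies in $U_2$. To treat the rest, put $(X_1,X_2)=(\delta\xi,\delta\eta)$. On $[-7,7]^2$, equation (5) becomes
$$\frac{d\eta}{d\xi}=\tanh\big((1-\chi_0(|\xi|))\,\omega(\delta\xi,\delta\eta)\big).$$
Both $\omega$ and $d\omega$ vanish at the origin, so the right side is $O(\delta^2)$ in every $C^k$ norm. Now $x_2/\delta$ is the value at $\xi=7$ of the solution through $(\xi,\eta)$. By smooth dependence on initial data, $x_2/\delta-\eta=O(\delta^2)$ in every $C^k([-7,7]\times[-5,5])$.

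Scaling back gives the first estimate in (c). The second follows from the first, because
$$v_j^{-2}=1+2\langle dX_j,d(x_j-X_j)\rangle+|d(x_j-X_j)|^2.\qquad\square$$

## 4. The map

Let $\beta(r)=\exp(-r^2/(1-r^2))$ for $|r|<1$, and $\beta(r)=0$ otherwise. This function is smooth and even. It satisfies $-\beta'(r)\ge2r\beta(r)$ for $r\ge0$, and $\beta(3/4)>1/4$. Put
$$\mu(r)=40\,\delta\,\beta\Big(\frac r{4\delta}\Big).$$
Then $\mu$ is supported in $[-4\delta,4\delta]$, is nonincreasing on $[0,\infty)$, and satisfies
$$\mu\ge10\delta\ \text{ on }[0,3\delta],\qquad-\mu'\ge\frac{\mu}{8\delta}\ \text{ on }[\delta,\infty).\tag{7}$$
The function $\mu$ will separate the two centres of winding. The next lemma provides the small radii.

**Lemma 4.** *There is a smooth even function $\tau:\mathbb R\to(0,\delta^2]$ such that, for $j=1,2$:*

*(a) $\|\tau(x_j)v_j\|_{2,\alpha}\le\delta^2$;*

*(b) $\tau(x_j)v_j\to0$ uniformly as $|x_j|\to\infty$;*

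*(c) $-\tau'(x_j)>2\tau(x_j)\,(v_j+|dv_j|)$ wherever $x_j\ge\delta$.*

*Proof.* By Lemma 3(b), for each integer $k\ge1$ we can choose a positive integer $N_k$ with
$$N_k\delta k^{-2}>\max_j\ \sup_{|x_j|\le k}(v_j+|dv_j|).$$
Let $\beta_k(r)=\beta(r/k)^{N_k}$. For $r\ge\delta$ we have $-\beta_k'(r)\ge2N_k\delta k^{-2}\beta_k(r)$. So $\beta_k$ satisfies the strict inequality in (c) where $\delta\le x_j<k$. Both sides vanish where $x_j\ge k$.

By Lemma 3(b) again, the smooth function $\beta_k(x_j)v_j$ equals $\beta_k(X_j)$ outside a compact set. By (1), its $C^{2,\alpha}$ norm is finite. Choose $\gamma_k>0$ so small that
$$\gamma_k\|\beta_k\|_{C^k(\mathbb R)}\le2^{-k}\delta^2,\qquad \gamma_k\|\beta_k(x_j)v_j\|_{2,\alpha}\le2^{-k}\delta^2\quad(j=1,2).$$
Then $\tau=\sum_{k\ge1}\gamma_k\beta_k$ is smooth, even, positive and at most $\delta^2$. It satisfies (a) and (c). Where $|x_j|\ge k$, the first $k$ terms vanish, so $\tau(x_j)v_j\le2^{-k}\delta^2$. This gives (b). $\square$

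Set $m=1-\delta^{3/2}$. Define functions of one real variable by
$$\phi(r)=\int_0^r\frac{ds}{\mu(s)+\tau(s)},\qquad\lambda=\frac{m\mu}{\mu+\tau},\qquad\Gamma(r)=\int_0^r\lambda(s)\,ie^{i\phi(s)}\,ds\in\mathbb C.$$
For a function $u$ on $H$, put
$$V_j=e^uv_j,\qquad R_j=R_j(u)=\mu(x_j)(V_j-m)+\tau(x_j)V_j.\tag{8}$$
Our map is
$$F=(F_1,F_2):H\to\mathbb C^2=\mathbb R^4,\qquad F_j=\Gamma(x_j)+R_j\,e^{i\phi(x_j)}.\tag{9}$$
Since $\lambda(x_j)+R_j\phi'(x_j)=V_j$, we have
$$dF_j=e^{i\phi(x_j)}\,(dR_j+iV_j\,dx_j).$$
Hence $F$ is an immersion, with induced metric
$$G=e^{2u}g+dR_1^2+dR_2^2.\tag{10}$$
The rapidly varying phase $\phi$ does not appear in (10).

## 5. Making the curvature exactly $-1$

**Proposition 5.** *For small $\delta$ there is a smooth symmetric function $u$ with*
$$\|u\|_{2,\alpha}\le\delta^{3/4},\qquad\|u\|_0\le\delta^{7/4},$$
*for which the metric (10) has curvature $-1$.*

### 5.1. The equation

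Suppose first that $u$ and $R=(R_1,R_2)$ are smooth, and let $\tilde g=e^{2u}g$. Then $G$ is the metric of the graph of $R$ in $(H,\tilde g)\times\mathbb R^2$.

Let $E_1,E_2$ be the standard basis of $\mathbb R^2$. The vectors $(-\operatorname{grad}_{\tilde g}R_j,E_j)$ span the normal space of the graph. Their Gram matrix is
$$M=I+e^{-2u}\big(\langle dR_j,dR_l\rangle\big)_{j,l}.$$
The inner products of the second fundamental form with these normals are the $\tilde g$-Hessians
$$S_j=\nabla^2R_j-du\otimes dR_j-dR_j\otimes du+\langle du,dR_j\rangle\,g.$$
The determinant of $G$ relative to $\tilde g$ is $\det M$, and the curvature of $\tilde g$ is $-e^{-2u}(1+\Delta u)$. The Gauss equation of the graph therefore reads
$$K_G\det M=-e^{-2u}(1+\Delta u)+\tfrac12e^{-4u}\sum_{j,l}(M^{-1})_{jl}\big(\operatorname{tr}S_j\operatorname{tr}S_l-\langle S_j,S_l\rangle\big).$$
Put $L=\Delta-2$. Then $K_G=-1$ is equivalent to
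$$Lu=\mathcal N(u):=e^{2u}-1-2u+Q(u,R(u)),\tag{11}$$
where
$$Q(u,R)=e^{2u}(\det M-1)+\tfrac12e^{-2u}\sum_{j,l}(M^{-1})_{jl}\big(\operatorname{tr}S_j\operatorname{tr}S_l-\langle S_j,S_l\rangle\big).$$
Equation (11) is of second order, so it makes sense for $u\in C^{2,\alpha}$.

In normal coordinates, $Q$ is a quadratic form in $(\partial R,\partial^2R)$. Its coefficients are smooth functions of the point and of $(u,\partial u,\partial R)$, since $M\ge I$. They depend neither on $\delta$ nor on the centre of the chart. Consequently, if $\|u\|_{2,\alpha},\|u'\|_{2,\alpha}\le1$ and $\|R\|_{2,\alpha},\|R'\|_{2,\alpha}\le\rho\le1$, then
$$\begin{aligned}\|Q(u,R)\|_{0,\alpha}&\le C\rho^2,\\ \|Q(u,R)-Q(u',R')\|_{0,\alpha}&\le C\rho^2\|u-u'\|_{2,\alpha}+C\rho\|R-R'\|_{2,\alpha}.\end{aligned}\tag{12}$$
The same estimates hold pointwise, with absolute values on the left and norms of 2-jets in place of the $C^{2,\alpha}$ norms.

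### 5.2. The linear estimate

By Lemma 3(b), both functions $\mu(x_j)$ are supported in the thin cross
$$\Sigma=\{|X_1|\le4\delta\}\cup\{|X_2|\le4\delta\}.$$
Their second derivatives are large, and we compensate by using the thinness of $\Sigma$. Define
$$\|w\|_*=\|w\|_{2,\alpha}+\delta^{-1}\|w\|_0,\qquad\|f\|_\sharp=\|f\|_{0,\alpha}+\delta^{-1}\sup_{H\setminus\Sigma}|f|.$$

**Lemma 6.** *The operator $L:C^{2,\alpha}\to C^{0,\alpha}$ is invertible, and $\|L^{-1}f\|_*\le C\|f\|_\sharp$.*

*Proof.* The function $y_0$ is positive, tends to infinity, and satisfies $Ly_0=0$. If $w$ is bounded and $Lw=0$, the maximum principle on large discs gives $|w|\le ty_0$ for every $t>0$. So $L$ is injective.

Next we construct a barrier. Put $q(r)=\sqrt{r^2+\delta^2}$ and $b=e^{-q}$. Then $rb'(r)\le0$ and $b''\le(1-q'')b$. By (1),
$$-L\big(b(X_j)\big)=2b(X_j)-b''(X_j)-\tanh X_j\;b'(X_j)\ge\big(1+q''(X_j)\big)\,b(X_j).$$
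Since $q''=\delta^2/q^3$, the right side is positive everywhere. On $\{|X_j|\le4\delta\}$ it is at least $c/\delta$, for some $c>0$. Given $f\in C^{0,\alpha}$, the nonnegative function
$$B=\frac\delta c\,\|f\|_0\,\big(b(X_1)+b(X_2)\big)+\frac12\sup_{H\setminus\Sigma}|f|$$
therefore satisfies $-LB\ge|f|$.

Solve $Lw_k=f$ with zero boundary values on an exhausting sequence of discs [GT, Theorem 6.14]. The maximum principle gives $|w_k|\le B$. By the interior Schauder estimates [GT, Theorem 6.2], a subsequence converges locally in $C^2$ to a solution $w$ on $H$ with $|w|\le B$. In particular $\delta^{-1}\|w\|_0\le C\|f\|_\sharp$.

All discs of radius $2$ in $H$ are isometric. So the interior estimates also give $\|w\|_{2,\alpha}\le C(\|w\|_0+\|f\|_{0,\alpha})$. $\square$

### 5.3. Proof of Proposition 5

Let $\mathcal B$ be the set of symmetric $u\in C^{2,\alpha}$ with $\|u\|_*\le\delta^{3/4}$. It is a complete metric space.

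By (2), $\|ww'\|_*\le C\|w\|_*\|w'\|_*$. Expanding in power series, we obtain for $u,u'\in\mathcal B$
$$\begin{aligned}\|e^u-e^{u'}\|_*&\le C\|u-u'\|_*,\\ \|(e^{2u}-2u)-(e^{2u'}-2u')\|_*&\le C\delta^{3/4}\|u-u'\|_*.\end{aligned}\tag{13}$$

We have $|\mu^{(k)}|\le C_k\delta^{1-k}$. Together with Lemma 3(c), this gives, for $0\le k\le3$,
$$|\nabla^k(\mu(x_j)v_j)|\le C\delta^{1-k},\qquad|\nabla^k(\mu(x_j)(v_j-m))|\le C\delta^{5/2-k}.$$
By (2) and (3), it follows that
$$\|\mu(x_j)v_jw\|_{2,\alpha}\le C\big(\delta\|w\|_{2,\alpha}+\delta^{-1-\alpha}\|w\|_0\big)\le C\delta^{-1/10}\|w\|_*$$
and
$$\|\mu(x_j)(v_j-m)\|_{2,\alpha}\le C\delta^{1/2-\alpha}=C\delta^{2/5}.$$
Now write
$$R_j(u)=\mu(x_j)(v_j-m)+\mu(x_j)v_j(e^u-1)+\tau(x_j)v_je^u.$$
The last two estimates, (13) and Lemma 4(a) give, for $u,u'\in\mathcal B$,
$$\|R(u)\|_{2,\alpha}\le C\delta^{2/5},\qquad\|R(u)-R(u')\|_{2,\alpha}\le C\delta^{-1/10}\|u-u'\|_*.\tag{14}$$
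Abbreviate $Q_u=Q(u,R(u))$. By (12) and (14),
$$\|Q_u\|_{0,\alpha}\le C\delta^{4/5},\qquad\|Q_u-Q_{u'}\|_{0,\alpha}\le C\delta^{3/10}\|u-u'\|_*.$$

On the open set $H\setminus\Sigma$ we have $R_j(u)=\tau(x_j)v_je^u$. There, Lemma 4(a) and the pointwise form of (12) give
$$|Q_u|\le C\delta^4,\qquad|Q_u-Q_{u'}|\le C\delta^4\|u-u'\|_*.$$
Combining these bounds with (13) and $\|\cdot\|_\sharp\le C\|\cdot\|_*$, we get
$$\|\mathcal N(0)\|_\sharp\le C\delta^{4/5},\qquad\|\mathcal N(u)-\mathcal N(u')\|_\sharp\le C\delta^{3/10}\|u-u'\|_*.$$

The map $L^{-1}\mathcal N$ preserves symmetry, by Lemma 3(a), the evenness of $\mu$ and $\tau$, and the injectivity of $L$. Since $4/5>3/4$, Lemma 6 shows that for small $\delta$ it is a contraction of $\mathcal B$ into itself. Its fixed point $u$ solves (11) and satisfies the stated bounds.

It remains to prove smoothness. Equation (11) has the form $\mathcal F(p,u,du,\nabla^2u)=0$ with $\mathcal F$ smooth. The Hessian of $u$ enters $S_j$ only through the term
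$$\big(\mu(x_j)+\tau(x_j)\big)V_j\,\nabla^2u,$$
whose coefficient is $O(\delta)$. The tensors $S_j$ are bounded, by (14). So the principal coefficient of the linearization at $u$ is $g^{-1}+O(\delta)$, which is positive definite. A $C^{2,\alpha}$ solution of a smooth second-order equation that is elliptic at that solution is $C^\infty$ [GT, Lemma 17.16]. Thus $u$ is smooth, and $K_G=-1$ by §5.1. $\square$

From now on $u$ is this solution. The metric $G\ge e^{-2}g$ is complete, and $H$ is simply connected. By the Killing–Hopf theorem, $(H,G)$ is isometric to $\mathbb H^2$. So $F$ is a smooth isometric immersion of the hyperbolic plane in $\mathbb R^4$.

## 6. The immersion is an embedding

We show that $R_j$ decreases as $|x_j|$ grows, whereas a self-intersection would require it not to decrease. Let $e_j=v_j^{-1}\partial/\partial x_j$ be the $g$-orthonormal frame of the net.

**Lemma 7.** *For small $\delta$ we have $0<R_j\le\delta/10$ on $H$. Moreover, for $l\ne j$,*
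$$e_jR_j+|e_lR_j|<0\qquad\text{wherever }x_j\ge\delta.\tag{15}$$

*Proof.* On $\{|x_j|\le4\delta\}$, Lemma 3 and Proposition 5 give
$$v_j=1+O(\delta^2),\qquad V_j-m=\delta^{3/2}+O(\delta^{7/4}),\qquad|dV_j|\le C\delta^{3/4}.\tag{16}$$
With (8) and Lemma 4(a), this shows that $0<R_j\le C\delta^2$ everywhere. The first assertion follows.

Differentiate (8), and evaluate $\mu,\tau$ and their derivatives at $x_j$. This gives
$$e_jR_j+|e_lR_j|\le\Big[\frac{\mu'\,(V_j-m)}{v_j}+2\mu|dV_j|\Big]+\Big[\tau'e^u+2\tau|dV_j|\Big].$$
The first bracket vanishes for $x_j\ge4\delta$. For $\delta\le x_j\le4\delta$, by (7) and (16), it is at most
$$\mu\,\big(-\delta^{1/2}/16+C\delta^{3/4}\big)\le0.$$
Since $|du|\le1$, we have $|dV_j|\le e^u(v_j+|dv_j|)$. So the second bracket is strictly negative by Lemma 4(c). $\square$

Write $F_j=P(x_j,R_j)$, where
$$P(r,\rho)=\Gamma(r)+\rho\,e^{i\phi(r)},\qquad r\in\mathbb R,\quad0\le\rho\le\delta/10.$$
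Since $\phi$ is odd and $\lambda$ is even, $P(-r,\rho)=\overline{P(r,\rho)}$. Hence $\sigma_j$ conjugates $F_j$ and preserves the other component of $F$.

**Lemma 8.** *For small $\delta$:*

*(a) $\operatorname{sign}\operatorname{Im}P(r,\rho)=\operatorname{sign}r$.*

*(b) If $0\le r<r'$ and $P(r,\rho)=P(r',\rho')$, then $r>\delta$ and $\rho\le\rho'$.*

*Proof.* We have $|\Gamma'|=\lambda\le1$, and $\Gamma$ is constant on $[4\delta,\infty)$. On $[0,3\delta]$, (7) and $\tau\le\delta^2$ give, for small $\delta$,
$$0<\phi'\le\frac1{10\delta},\qquad0\le\phi\le0.3,\qquad\lambda\ge0.99.$$
So $\operatorname{Im}\Gamma'=\lambda\cos\phi\ge0.9$ there. It follows that
$$\begin{aligned}\operatorname{Im}P(r,\rho)&\ge0.9\,r&&(0\le r\le3\delta),\\ \operatorname{Im}P(r,\rho)&\ge2.7\delta-\delta-0.1\delta=1.6\,\delta&&(r\ge3\delta).\end{aligned}\tag{17}$$
With the conjugation symmetry, this proves (a).

For (b), call the common value $z$, and suppose that $r\le\delta$. Then $|z|\le1.1\delta$, so $r'<3\delta$ by (17). Using the real inner product on $\mathbb C$, put
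$$\psi(s)=\langle z-\Gamma(s),\,ie^{i\phi(s)}\rangle.$$
This function vanishes at both $r$ and $r'$. But on $[0,3\delta]$,
$$\psi'=-\lambda-\phi'\,\langle z-\Gamma,e^{i\phi}\rangle\le-0.99+\frac{4.1\,\delta}{10\,\delta}<0.$$
This contradiction shows that $r>\delta$.

For the remaining inequality we use the classical Tait–Kneser argument on nested osculating circles. Put $\zeta=\Gamma-m\mu e^{i\phi}$. Then $\zeta'=-m\mu'e^{i\phi}$. Since $\mu$ is nonincreasing on $[0,\infty)$,
$$|\zeta(r)-\zeta(r')|\le m\mu(r)-m\mu(r').$$
Also $|z-\zeta(r)|=\rho+m\mu(r)$ and $|z-\zeta(r')|=\rho'+m\mu(r')$. The triangle inequality now gives $\rho\le\rho'$. $\square$

### Proof of Theorem 1

Identify $H$ with $\mathbb R^2$ by means of $(x_1,x_2)$.

*Injectivity.* Suppose that $F(p)=F(q)$ with $p=(p_1,p_2)\ne q=(q_1,q_2)$. By Lemma 8(a), $p_j$ and $q_j$ have the same sign. Applying the same reflections to both points, we may assume that all four coordinates are nonnegative.

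For each $j$ with $p_j\ne q_j$, put $s_j=\operatorname{sign}(q_j-p_j)$. Lemma 8(b) gives
$$p_j,q_j>\delta,\qquad s_j\big(R_j(q)-R_j(p)\big)\ge0.\tag{18}$$

If $p$ and $q$ differ only in the $j$-th coordinate, then (15) gives $e_jR_j<0$ on the segment joining them. This contradicts (18).

Suppose they differ in both coordinates. The compact coordinate rectangle with opposite corners $p,q$ lies in $\{x_1,x_2>\delta\}$. On it, by (15), the vector field $Z=s_1e_1+s_2e_2$ satisfies
$$Z(s_1R_1)<0,\qquad Z(s_2R_2)<0.$$
Follow the trajectory of $Z$ from $p$. Each $s_jx_j$ increases at the rate $1/v_j$, which has a positive lower bound on the rectangle. So the trajectory stays in the rectangle until a first time, positive and finite, at which $x_l=q_l$ for some $l$.

Let $j$ be the other index, and continue along $s_je_j$ until $q$ is reached. This second arc may be trivial. By (15), $s_jR_j$ strictly decreases along the whole path from $p$ to $q$. This again contradicts (18). Hence $F$ is injective.

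*Continuity of the inverse.* Suppose that $F(p^k)\to F(p)$. We claim that the sequence $p^k$ is bounded.

If not, then after passing to a subsequence and applying a reflection, $x_j(p^k)\to+\infty$ for some $j$. By Lemma 4(b), $R_j(p^k)\to0$. Hence
$$P(x_j(p),R_j(p))=F_j(p)=\Gamma(4\delta)=P(r',0)\qquad\text{for every }r'\ge4\delta.$$
Lemma 8(a) gives $x_j(p)>0$. Taking $r'>x_j(p)$ in Lemma 8(b) then gives $R_j(p)\le0$, contrary to Lemma 7.

So the sequence is bounded. By injectivity its only accumulation point is $p$, and therefore $p^k\to p$.

Thus $F$ is a smooth isometric embedding of $(H,G)\cong\mathbb H^2$. Finally, $|F_j|\le4.1\delta$, so the image lies in the ball of radius $6\delta$ about the origin. Since $\delta$ can be arbitrarily small, the theorem follows. $\blacksquare$

## 7. Proof of Theorem 2

By scaling, Theorem 1 holds for the complete simply connected plane of any constant negative curvature. We use the well-known embedding of $\mathbb H^n$ in a product of such planes. In horospherical coordinates its metric is
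$$dt^2+e^{2t}\sum_{k=1}^{n-1}dz_k^2=\sum_{k=1}^{n-1}\Big(\frac{dt^2}{n-1}+e^{2t}dz_k^2\Big).$$
Each summand is a complete metric of curvature $-(n-1)$ on the $(t,z_k)$-plane. So
$$(t,z)\mapsto\big((t,z_1),\dots,(t,z_{n-1})\big)$$
is an isometric embedding into a product of $n-1$ such planes. Applying Theorem 1 to each factor embeds $\mathbb H^n$ in $\mathbb R^{4n-4}$.

For the proper embedding, let $w\in\mathbb R^n$ and $s=|w|^2$. For $\kappa>0$, the hyperboloid model of curvature $-\kappa$ gives the metric
$$g_\kappa=|dw|^2-\frac{\kappa\,ds^2}{4(1+\kappa s)}$$
on $\mathbb R^n$. Hence
$$g_1=g_2+d\Psi^2,\qquad\Psi(w)=\int_0^{|w|^2}\frac{ds}{2\sqrt{(1+s)(1+2s)}}.$$
The function $\Psi$ is smooth and proper. By the first part and scaling, there is a smooth isometric embedding $f:(\mathbb R^n,g_2)\to\mathbb R^{4n-4}$. Then $(f,\Psi)$ is a proper smooth isometric embedding of $(\mathbb R^n,g_1)=\mathbb H^n$ in $\mathbb R^{4n-3}$. $\blacksquare$
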